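\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\title{Optimal stability of Llarull's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a closed spin manifold of dimension $n\ge3$ with scalar curvature at least $n(n-1)-\varepsilon$ and an area non-increasing map of degree $d\ne0$ to $S^n$.
We show that, once $\varepsilon$ is below a dimensional threshold, the manifold contains $|d|$ disjoint almost round spheres, each cut off by a hypersurface of area $O(\varepsilon^{(n-1)/(n-2)})$.
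All constants depend only on $n$, and all rates are optimal.
The same holds for even dimensional simply connected targets with positive curvature operator, and for simply connected symmetric spaces with non-zero Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}

By Llarull's theorem \cite{Llarull}, an area non-increasing map $f$ of non-zero degree from a closed connected spin manifold $(M^n,g)$, $n\ge3$, with $R_g\ge n(n-1)$ to the round sphere $(S^n,g_0)$ is an isometry.
M.~Gromov's \emph{spherical stability problem} asks what remains of this when $R_g\ge n(n-1)-\varepsilon$.
Examples of P.~Sweeney \cite{Sweeney} show that one has to either discard a part of $M$ or add a hypothesis.
B.~Allen, E.~Bryden and D.~Kazaras \cite{ABK} took the second route in dimension 3, assuming bounds which include one on the Cheeger constant.

S.~Hirsch and Y.~Zhang \cite[Theorem 1.1]{HZ} took the first route in all dimensions.
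Their result involves the largest number $N$ of preimages of a regular value of $f$.
For $\varepsilon\le(CN^2)^{-1}$ they split $M$ into sets $\mathcal G,\mathcal B_1,\mathcal B_2$ with
\begin{equation}\label{eq:HZ}
|g-f^*g_0|_g\le\sqrt\varepsilon\ \text{ on }\mathcal G,\qquad
|\partial\mathcal B_1|_g+|\mathcal B_2|_g+|S^n\setminus f(\mathcal G)|_{g_0}\le CN\sqrt\varepsilon .
\end{equation}
Here we remove $N$ from both the hypothesis and the conclusion, separate and count the individual spheres, and find the optimal rates.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there are $\varepsilon_0,C>0$, depending only on $n$, with the following property.
Let $(M^n,g)$ be a closed connected spin manifold with $R_g\ge n(n-1)-\varepsilon$, where $0<\varepsilon\le\varepsilon_0$.
Let $f:(M,g)\to(S^n,g_0)$ be a smooth area non-increasing map of degree $d\ne0$.
Then $M$ contains $|d|$ disjoint connected smooth domains $\Omega_j$, each of which satisfies
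\begin{gather}
|\partial\Omega_j|_g\le C\varepsilon^{\frac{n-1}{n-2}},\qquad |S^n\setminus f(\Omega_j)|_{g_0}\le C\varepsilon^{\frac n{n-2}},\label{eq:main1}\\
\big||\Omega_j|_g-|S^n|_{g_0}\big|+\int_{\Omega_j}\min\{1,|g-f^*g_0|_g\}\,dV_g\le C\varepsilon.\label{eq:main2}
\end{gather}
Moreover, for every $\tau\in(0,1]$ there is a smooth set $\mathcal G_j\subset\Omega_j$ on which $f$ is an embedding whose Jacobian has the sign of $d$, and
\begin{equation}\label{eq:main3}
|g-f^*g_0|_g\le\tau\ \text{ on }\mathcal G_j,\qquad
|\Omega_j\setminus\mathcal G_j|_g+|S^n\setminus f(\mathcal G_j)|_{g_0}\le C\frac\varepsilon\tau .
\end{equation}
\end{theorem}

The exponents in \eqref{eq:main1} and \eqref{eq:main2}, the rate $\varepsilon/\tau$ and the number $|d|$ are optimal, see Proposition \ref{prop:example}.
The power $\frac{n-1}{n-2}$ is that of the Penrose inequality.
It also appears in the work of G.~Wang and Y.~Zhang \cite{WZ}, who extended the stability theorem of C.~Dong and A.~Song \cite{DS} for the positive mass theorem to all dimensions.

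\begin{remark}
Taking $\tau=\sqrt\varepsilon$, $\mathcal G=\mathcal G_1$, $\mathcal B_1=M\setminus\Omega_1$ and $\mathcal B_2=\Omega_1\setminus\mathcal G_1$ gives \eqref{eq:HZ} with $N$ replaced by $1$ and with a much smaller boundary.
It is observed in \cite{HZ} that long chains of spheres force a dependence on $N$.
Such a loss only arises when the errors of many spheres are added up.
\end{remark}

\subsection{Other target manifolds}

S.~Goette and U.~Semmelmann \cite{GS} extended Llarull's theorem to targets with non-negative curvature operator and non-zero Euler characteristic.
For positive curvature operator, a stability result was anticipated in \cite[Appendix A]{HZ}.
We confirm this for simply connected targets and also include spaces such as $\mathbb{CP}^m$, $\mathbb{HP}^m$ and $S^2\times S^2$.

\begin{theorem}\label{thm:targets}
Let $(Y^n,g_0)$ be closed, simply connected and of even dimension $n\ge4$.
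Suppose that $Y$ has positive curvature operator, or that $Y$ is a symmetric space with $\chi(Y)\ne0$.
Let $(M^n,g)$ be closed, connected and oriented, and let $f:M\to Y$ be a smooth area non-increasing map of degree $d\ne0$ with $w_2(M)=f^*w_2(Y)$ and $R_g\ge R_{g_0}\circ f-\varepsilon$.
Then the conclusions of Theorem \ref{thm:main} hold with $Y$ in place of $S^n$, for $0<\varepsilon\le\varepsilon_0(Y,g_0)$ and with $C=C(Y,g_0)$.
\end{theorem}

As in \cite{HZ}, we cut along level sets of the length of a twisted spinor $\phi$ and use a Poincar\'e inequality on the target.
The main new step is Theorem \ref{thm:regular}: each component of the set where $|\phi|$ is almost maximal covers the target essentially once, and satisfies a Faber--Krahn inequality at all small scales.
It comes from bounding the Green's function of the Dirac operator by a power of a scalar Green's function.
This bound is related to the spinorial proofs of the positive mass theorem in \cite{AH,HH}, and is an analogue of T.~Colding's gradient estimate \cite{Colding}.
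In odd dimensions we use the spectral flow of Y.~Li, G.~Su and X.~Wang \cite{LSW}, in the form given by C.~B\"ar and R.~Ziemke \cite{BZ}.
One step uses compactness, so unlike in \cite{HZ} our constants are not explicit.

\section{Sheets, regular points, and necks}

Throughout, $(Y^n,g_0)$ is closed, simply connected and oriented, $n\ge3$, $(M^n,g)$ is closed, connected and oriented, and $f:M\to Y$ is smooth and area non-increasing.
Constants $c,C>0$ depend only on $(Y,g_0)$ unless stated otherwise.
We omit volume elements and write $|\partial E|$ for the perimeter of a set $E$.

\subsection{Definitions and preliminaries}

Let $\mu_1\ge\dots\ge\mu_n\ge0$ be the singular values of $df$ and $J$ its signed Jacobian.
Since $\mu_1\mu_2\le1$, every product of at least two of the $\mu_i$ is at most $1$. Note that $\mu_1$ may be large.
The distortion
\[
\dd=\min\{1,\max\nolimits_i|\log\mu_i|\}
\]
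is comparable to $\min\{1,|g-f^*g_0|_g\}$, and $0\le1-|J|\le C\dd$.

For a bounded function $u$ of bounded variation, set $f_*u(q)=\sum_{f(x)=q}u(x)\operatorname{sgn}J(x)$, and let $N_E=f_*1_E$.
Denote the push-forward of measures by $f_\#$.
Since $f^*$ does not increase the norm of $(n-1)$-forms, the area formula and Stokes' theorem give
\begin{equation}\label{eq:push}
|\nabla f_*u|\le f_\#|\nabla u|,\qquad f_\#(1_E\vol)-N_E\vol=f_\#\big((1-J)1_E\vol\big).
\end{equation}
As $N_E$ is integer valued, the Sobolev inequality on $Y$ yields, for a median $m\in\mathbb Z$ of $N_E$,
\begin{equation}\label{eq:median}
\int_Y|N_E-m|\le C|\partial E|^{\frac n{n-1}},\qquad \big||E|-m|Y|\big|\le C|\partial E|^{\frac n{n-1}}+\int_E(1-J).
\end{equation}

\begin{definition}
A set $E\subset M$ is a $\tau$-sheet if $|\partial E|+\int_E(1-J)+\int_Y|N_E-1|\le\tau$.
\end{definition}

\begin{lemma}\label{lem:sheet}
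Let $\tau$ be small and let $E$ be a $\tau$-sheet.
\begin{enumerate}
\item[(a)] We have $||E|-|Y||\le\tau$. There is $E'\subset E$ with $|E\setminus E'|\le5\tau$ on which $f$ is injective and $J>0$. If $E$ is a smooth domain, $E'$ can be chosen open.
\item[(b)] If $\rho$ is Lipschitz, $|\rho|\le1$, and $\rho_E$ is its mean on $E$, then $\int_E|\rho-\rho_E|\le C(\tau+\int_E|\nabla\rho|)$.
\item[(c)] If $\tilde E$ is a $\tau$-sheet with $|E\cup\tilde E|\le\frac54|Y|$, then $E\cap\tilde E$ is a $C\tau$-sheet.
\end{enumerate}
\end{lemma}

\begin{proof}
The volume bound follows from \eqref{eq:push}.
The number of preimages in $E$ has integral at most $|Y|+\tau$ over $Y$, and vanishes on a set of measure at most $\tau$.
Hence its integral over the set where it exceeds $1$ is at most $4\tau$.
For (a), let $E'$ consist of the points of $E$ with $J>0$ whose image has no other preimage in $E$, or in $\overline E$ if $E$ is smooth.
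For (b), apply the Poincar\'e inequality on $Y$ to $f_*(\rho1_E)$, which pulls back to $\rho$ on $E'$.
For (c), the volume of $E\cap\tilde E$ forces $m=1$ in \eqref{eq:median}.
\end{proof}

On a Dirac bundle we write $D^2=\nabla^*\nabla+\mathcal R$, so that
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|\phi|^2=|\nabla\phi|^2+\langle\mathcal R\phi,\phi\rangle-\operatorname{Re}\langle D^2\phi,\phi\rangle.
\end{equation}
For $y\in M$ and $a>0$, define a probability measure by $\nu_y^a(u)=a\,((a-\Delta)^{-1}u)(y)$.
We identify it with its density. It satisfies
\begin{equation}\label{eq:nu}
\nu_y^a(\Delta u)=a\big(\nu_y^a(u)-u(y)\big).
\end{equation}
Let $\mathsf R=(1-\Delta)^{-1}=\int_0^\infty e^{-t}e^{t\Delta}dt$, so that $\mathsf R^2=\int_0^\infty te^{-t}e^{t\Delta}dt$.
For $0\le h\le2$, the Cauchy--Schwarz inequality and the bound $\mathsf Rh\le2T+T^{-1}\mathsf R^2h$, valid for all $T>0$, give
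\begin{equation}\label{eq:R}
\mathsf R^2h\le2\sqrt{\mathsf Rh},\qquad \mathsf Rh\le3\sqrt{\mathsf R^2h}.
\end{equation}

\begin{definition}
Let $0<\delta<1$. A point $y\in M$ is $\delta$-regular if $\nu_y^1(1-J)<\delta$, and some Dirac bundle over $M$ with $\mathcal R\ge-\delta$ has a smooth section $\phi$ with
\[
|\phi|\le1,\qquad |D\phi|\le\delta,\qquad |D^2\phi|\le\delta,\qquad|\phi(y)|^2>1-\delta .
\]
\end{definition}

The $\delta$-regular points form an open set.
At such a point, \eqref{eq:bochner}--\eqref{eq:R} give $\nu_y^1(1-|\phi|^2)\le5\delta$ and $\nu^1_y(\mathsf R(1-J))\le2\sqrt\delta$. By Markov's inequality,
\begin{equation}\label{eq:most}
\nu_y^1(\{\text{points that are not $\delta$-regular}\})\le7\delta\qquad\text{if $y$ is $\delta^4$-regular}.
\end{equation}

\subsection{Optimality of the rates}

\begin{proposition}\label{prop:example}
For small $\varepsilon$ there are examples $(M,g,f)$ as in Theorem \ref{thm:main}, with $f$ $1$-Lipschitz and of degree one, of each of the following kinds.
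\begin{enumerate}
\item[(a)] Every domain $\Omega$ satisfying \eqref{eq:main2} has $|\partial\Omega|\ge c\varepsilon^{\frac{n-1}{n-2}}$ and $|S^n\setminus f(\Omega)|\ge c\varepsilon^{\frac n{n-2}}$.
\item[(b)] The bound $|g-f^*g_0|_g\ge c\varepsilon$ holds everywhere.
\item[(c)] For a given $\tau\in[\varepsilon,\frac12]$, every set $\mathcal G$ on which $|g-f^*g_0|_g\le\tau$ has $|S^n\setminus f(\mathcal G)|\ge c\varepsilon/\tau$.
\end{enumerate}
Moreover, for every $d\ge1$ there are examples of degree $d$ in which no $d+1$ disjoint domains satisfy \eqref{eq:main2}.
\end{proposition}

\begin{proof}
Write $\varepsilon=n(n-1)m$ and use polar coordinates $(\vartheta,\xi)\in[0,\pi]\times S^{n-1}$ on $S^n$.

(a) Let $\varphi$ be the non-constant smooth periodic solution of $\varphi'^2=1-(1-m)\varphi^2-m\varphi^{2-n}$.
The Schwarzschild--de Sitter metric $g=dt^2+\varphi^2g_{S^{n-1}}$ has $R_g=n(n-1)-\varepsilon$.
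We have $\max\varphi=1$, $\varrho:=\min\varphi\sim m^{1/(n-2)}$ and $\varphi'^2\le1-\varphi^2$.
As $m\to0$, the length of a bead between two consecutive necks tends to $\pi$, and its volume tends to $|S^n|$.
Let $M=S^1\times S^{n-1}$ consist of five beads.

On three consecutive beads let $f(t,\xi)=(\vartheta(t),\xi)$, with $\vartheta$ non-decreasing from $0$ to $\pi$.
On the middle one take $\sin\vartheta=\varphi$.
On the outer two let $\vartheta$ vary only where $\varphi\ge\frac12$, with $\vartheta'\le C\varrho$.
Smooth $\vartheta$ at the two necks, keeping $\sin\vartheta\le\varphi$ and $\vartheta'\le1$.
On the remaining two beads let $f$ depend only on $t$ and run back along a meridian with speed at most one.

Suppose that $\Omega$ satisfies \eqref{eq:main2}.
Up to a null set, the polar caps of radius $\varrho$ are covered only by points with $\dd=1$ and $|J|\le C\varrho^n$.
Hence $|S^n\setminus f(\Omega)|\ge c\varrho^n$.
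Next, let $A(t)$ be the fraction of $\{t\}\times S^{n-1}$ lying in $\Omega$. Its mean over $M$ tends to $\frac15$.
If the oscillation of $A$ is at least $\frac1{10}$, then $|\partial\Omega|\ge\frac1{10}|S^{n-1}|\varrho^{n-1}$.
Otherwise, the isoperimetric inequality on the slices gives $|\partial\Omega|\ge c$.
The $d$-fold cyclic covers of $M$ prove the last assertion of the proposition.

(b), (c) Let $g=L^2g_0$ on $S^n$, where $L^{-2}=1-m$.
For (b), take the identity map.
For (c), take $f(\vartheta,\xi)=(\Theta(\vartheta),\xi)$, where $\Theta-\vartheta$ is a smoothed sawtooth supported in $[\frac\pi4,\frac{3\pi}4]$.
We can arrange that $0<\Theta'\le L$, and that $\Theta'=1-\tau$ on a set of length $c\varepsilon/\tau$.
If the teeth are fine enough, then $\sin\Theta\le L\sin\vartheta$, so $f$ is a $1$-Lipschitz diffeomorphism.
Finally, $|g-f^*g_0|_g>\tau$ wherever $\Theta'=1-\tau$.
\end{proof}

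\section{The geometry of the regular set}

\begin{theorem}\label{thm:regular}
There are $\delta_0,v_0,c>0$, depending only on $(Y,g_0)$, such that the following holds for every connected open set $W\subset M$ of $\delta_0$-regular points.
\begin{enumerate}
\item[(a)] $|W|\le\frac54|Y|$.
\item[(b)] Let $u\ge0$ be Lipschitz on $M$ and smooth on $U=\{u>0\}$, with $\Delta u\ge-\lambda\max u$ on $U$ for some $\lambda\ge0$. If $U\subset W$ and $0<|U|\le v_0$, then $\lambda\ge c|U|^{-2/n}$.
\end{enumerate}
\end{theorem}

\subsection{Green's functions}

To make the Dirac operators invertible, we multiply by the round $2$-sphere $\Sigma$ of radius $\frac12$.
Let $\bar M=M\times\Sigma$, $\bar Y=Y\times\Sigma$, $\bar f=f\times\operatorname{Id}$ and $k=n+2\ge5$.
The map $\bar f$ has Jacobian $J$ and does not increase $(k-1)$-volumes, so \eqref{eq:push} holds for it.
Write $B_\rho$ for a ball in $\R^k$.
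Sets of small volume in $\bar Y$ satisfy the isoperimetric inequality with an asymptotically Euclidean constant \cite{BM}.
Applying this to the level sets of $N_E$, for $E\subset\bar M$, gives
\begin{equation}\label{eq:iso}
\int_EJ\le\int_{\bar Y}|N_E|\le(1+o(1))\,|B_1|\left(\frac{|\partial E|}{|\partial B_1|}\right)^{\frac k{k-1}}\qquad\text{as }|E|\to0.
\end{equation}

In the rest of the proof of Theorem \ref{thm:regular}, $r>0$ is small and $\delta=r^3$.
The symbol $o(\cdot)$ refers to $r\to0$, uniformly in $M$, $g$, $f$ and the points involved.
A point of $\bar M$ is called $\delta'$-regular if its projection to $M$ is, and \emph{regular} means $\delta$-regular.

Let $x$ be regular, with section $\phi$.
Tensoring with the spinor bundle of $\Sigma$ gives a Dirac bundle over $\bar M$ with $\bar D^2=D^2+D_\Sigma^2$, whose curvature term is at least $2-\delta\ge\frac32$.
Let $\Phi$ be the product of $\phi$ with a unit Killing spinor of $\Sigma$.
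Then $|\Phi|\le1$, $|\bar D\Phi|\le3$ and $|\bar D^2\Phi|\le5$.
Put $\omega=(k-2)|\partial B_1|$ and $\gamma=\frac{k-1}{k-2}\le\frac43$, and define $G=G_x$, $\alpha$, $\beta$ and $w$ by
\[
(1-\Delta)G=\omega\delta_x,\qquad \bar D^2\alpha=\omega\delta_x\frac{\Phi(x)}{|\Phi(x)|},\qquad\beta=\bar D\alpha,\qquad |\beta|=(k-2)w^\gamma .
\]
Here $\delta_x$ is the Dirac measure.
Near $x$, the functions $G$, $|\alpha|$ and $w$ are all asymptotic to $d(x,\cdot)^{2-k}$.
Away from $x$ we have $\bar D\beta=0$, and hence the refined Kato inequality $|\nabla\beta|^2\ge\frac k{k-1}|\nabla|\beta||^2$.
With \eqref{eq:bochner} we obtain $\Delta|\alpha|\ge|\alpha|$ and $\Delta w\ge w$ weakly on $\bar M\setminus\{x\}$.
By the maximum principle,
\begin{equation}\label{eq:comparison}
|\alpha|\le G,\qquad\theta:=w/G\le1.
\end{equation}

Let $\zeta$ be Lipschitz with $0\le\zeta\le1=\zeta(x)$. Testing the equation for $\alpha$ with $\zeta\Phi$ gives
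\begin{equation}\label{eq:flux}
\begin{split}
(1-\delta)\omega&\le\operatorname{Re}\int\Big(\langle\beta,\nabla\zeta\cdot\Phi\rangle+\langle\alpha,\nabla\zeta\cdot\bar D\Phi+\zeta\bar D^2\Phi\rangle\Big)\\
&\le\int|\beta||\nabla\zeta|+3\int G|\nabla\zeta|+5\int G\zeta .
\end{split}
\end{equation}
Set $b=G^{-1/(k-2)}$ and $E(\rho)=E_x(\rho)=\{b<\rho\}$.
We have $\int G=\omega$ and $\int G(1-J)\le\omega\delta$.
For regular values, the divergence theorem gives
\begin{equation}\label{eq:Gflux}
\int_{\{G=t\}}|\nabla G|\le\omega,\qquad\text{that is,}\qquad\int_{\{b=\rho\}}|\nabla b|\le|\partial B_\rho|.
\end{equation}

\begin{lemma}\label{lem:green}
For all $\rho>0$,
\begin{equation}\label{eq:UI}
\int_{E(\rho)}G\le C(\rho^2+\delta).
\end{equation}
For each fixed $s>0$ and $\rho=sr$,
\begin{equation}\label{eq:euclid}
|E(\rho)|=|B_\rho|+o(r^k),\qquad\int_{E(\rho)}\Big((1-J)+(1-\theta)+(|\nabla b|-1)^2\Big)=o(r^k).
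\end{equation}
\end{lemma}

\begin{proof}
Let $V_j=|\{G>2^j\}|\le\omega2^{-j}$ and $d_j=\int_{\{G>2^j\}}(1-J)$, so that $\sum2^jd_j\le2\omega\delta$.
By \eqref{eq:Gflux} and the coarea formula, some level set of $G$ between $2^j$ and $2^{j+1}$ has area at most $(\omega V_j2^{-j})^{1/2}$.
For $j\ge j_0(Y)$, \eqref{eq:iso} and Young's inequality give
\[
V_{j+1}\le C(V_j2^{-j})^{\frac k{2k-2}}+d_j\le\tfrac14V_j+C2^{-\frac{jk}{k-2}}+d_j .
\]
Multiply by $2^{j+1}$ and iterate.
Since $\frac2{k-2}<1$, we obtain $\sum_{i\ge j}2^iV_i\le C(2^{-2j/(k-2)}+\delta)$, which proves \eqref{eq:UI}.

Now let $\rho=sr$. Then $\int_{E(\rho)}(1-J)\le\omega\delta\rho^{k-2}=o(r^k)$.
We bound $|E(\rho)|$ from above by the method of G.~Talenti \cite{Talenti}.
Define $R(t)$ by $|B_{R(t)}|=|E(t)|$, suppose that $R(\rho)\ge\rho$, and fix $K>1$.
For almost every $t\in[\rho,K\rho]$, \eqref{eq:iso}, \eqref{eq:Gflux} and the Cauchy--Schwarz inequality yield
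\[
(1-o(1))|\partial B_{R(t)}|^2\le|\partial E(t)|^2\le|\partial B_t|\,|\partial B_{R(t)}|\,R'(t).
\]
Integrating gives $R(\rho)^{2-k}\ge(1-o(1))(1-K^{2-k})\rho^{2-k}$.
As $K$ is arbitrary, $|E(\rho)|\le|B_\rho|+o(r^k)$.

Next take $\zeta=(1-(b/\rho)^k)_+$ in \eqref{eq:flux}.
The last two terms are $O(r)$, and $|\beta|=(k-2)\theta^\gamma b^{1-k}$.
Hence $\int_{E(\rho)}\theta^\gamma|\nabla b|\ge|B_\rho|-o(r^k)$, while $\int_{E(\rho)}|\nabla b|^2\le|B_\rho|$ by \eqref{eq:Gflux}. Therefore
\[
0\le\int_{E(\rho)}\Big((|\nabla b|-\theta^\gamma)^2+1-\theta^{2\gamma}\Big)\le|E(\rho)|-|B_\rho|+o(r^k)\le o(r^k),
\]
and \eqref{eq:euclid} follows.
\end{proof}

\subsection{The Faber--Krahn inequality}

\begin{proof}[Proof of Theorem \ref{thm:regular}(b)]
We first show that $\theta$ stays close to $1$ at all scales below $r$.
The function $G-w$ is a non-negative supersolution of $1-\Delta$ away from $x$, and hence on all of $\bar M$.
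Let $\mathfrak m=(1-\Delta)(G-w)\ge0$. For regular values $t$,
\[
\int\min\{G/t,1\}\,d\mathfrak m=\int_{\{G=t\}}(1-\theta)|\nabla G|+\int_{\{G>t\}}(G-w).
\]
The left side is non-increasing in $t$.
By Lemma \ref{lem:green}, the right side is $o(1)$ for some $t\in[r^{2-k},(r/2)^{2-k}]$. Thus
\begin{equation}\label{eq:allscales}
\int_{\{G=t\}}(1-\theta)|\nabla G|=o(1)\qquad\text{uniformly for regular values }t\ge(r/2)^{2-k}.
\end{equation}
Let $\psi(s)=\min\{1,(s-1)_+\}$.
The Caccioppoli inequality for $\bar D^2\alpha=0$ with the cutoff $1-\psi(G/t)$, together with \eqref{eq:comparison} and \eqref{eq:Gflux}, gives
\begin{equation}\label{eq:beta}
\int_{\{G<t\}}|\beta|^2\le4k\int G^2|\nabla\psi(G/t)|^2\le Ct\qquad\text{for all }t>0.
\end{equation}

Now let $u$, $U$ and $\lambda$ be as in (b), but on $\bar M$, with $\max u=u(x)=1$ at a regular point $x$.
Then $\Delta u\ge-\lambda$ weakly on $\bar M$.
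Let $\rho\le r/2$, $t=\rho^{2-k}$ and $H=2w-G\le G$.
On $\{H>0\}$ we have $\theta>\frac12$, so $G\le C|\beta|^2G^{1-2\gamma}$ there.
Summing \eqref{eq:beta} over dyadic levels gives
\[
\int_{\{H>t\}}G\le Ct^{2-2\gamma}=C\rho^2 .
\]
Let $A=\{t<H<2t\}$.
Testing $(1-\Delta)H=\omega\delta_x-2\mathfrak m$ with $\psi(H/t)$ gives $\int_A|\nabla H|^2\le\omega t$.
The function $h=\int_0^H\psi(s/t)\,ds$ satisfies $\Delta h\ge t^{-1}|\nabla H|^21_A$ away from $x$.
Test this with $1-u$. The pole does not contribute, because $1-u$ vanishes to second order at $x$. We find
\[
\int_{A\setminus U}|\nabla H|^2\le t\lambda\int h\le Ct\lambda\rho^2 .
\]
On $A'=\{4t<G<8t,\ H<2t\}$ we have $\theta<\frac34$. So $\int_{A'}|\nabla G|^2=o(1)\,t$ by \eqref{eq:allscales}.

We apply \eqref{eq:flux} to $\zeta=\max\{\psi(H/t),\psi(G/4t)\}$.
This function vanishes on $\{G\le t\}$, equals $1$ on $\{G\ge8t\}$, and satisfies $t|\nabla\zeta|\le|\nabla H|1_A+|\nabla G|1_{A'}$.
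The last two terms of \eqref{eq:flux} are at most $C(\int_{E(\rho)}G)^{1/2}=o(1)$.
In the first term we use $|\beta|\le Ct^\gamma$ on $A\cap U\cap\{G<8t\}$, and \eqref{eq:beta} elsewhere. This gives
\[
\omega\le C(|U|\rho^{-k})^{1/2}+C(\lambda\rho^2)^{1/2}+o(1).
\]
Fix a small $r$.
If $|U|$ is small enough, we may take $\rho$ to be a large fixed multiple of $|U|^{1/k}$, and we obtain $\lambda\ge c|U|^{-2/k}$.

Finally, given $u$ on $M$, multiply it by the first Dirichlet eigenfunction of a disc of radius $K|U|^{1/n}$ in $\Sigma$. Then
\[
\lambda+CK^{-2}|U|^{-2/n}\ge cK^{-4/(n+2)}|U|^{-2/n}.
\]
The claim follows by choosing $K$ large and then $v_0$ small.
\end{proof}

\subsection{The volume bound}

We first show that $E_x(r)$ lies in a single layer over a ball.
By \eqref{eq:push} and \eqref{eq:euclid}, for every $A\subset E_x(sr)$ the measures $N_A\vol$ and $\bar f_\#(1_A\vol)$ differ by $o(r^k)$ in total variation.
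We use this without further mention.
For regular $x$, choose $p_x\in\bar Y$ minimizing $\|N_{E_x(r)}-1_{B(p_x,r)}\|_1$.

\begin{lemma}\label{lem:balls}
Consider any sequence of data $(M,g,f,r)$ with $r\to0$, and regular points $x,x'$.
After passing to a subsequence, there is $\iota\in\{0,1\}$ such that for every $s>0$
\begin{align}
\|N_{E_x(sr)}-1_{B(p_x,sr)}\|_1&=o(r^k),\label{eq:ball}\\
\|N_{E_x(r)\cap E_{x'}(sr)}-\iota\,1_{B(p_x,r)\cap B(p_{x'},sr)}\|_1&=o(r^k).\label{eq:lens}
\end{align}
\end{lemma}

\begin{proof}
Rescale the metrics so that the length $r$ becomes $1$. Then $\bar Y$ converges to $\R^k$ around any base points.
By \eqref{eq:Gflux}, \eqref{eq:euclid} and the coarea formula, we may change $s$ by $o(1)$ so that $|\partial E_x(s)|\le|\partial B_s|+o(1)$.
We do this for each such set below.

Thus $N=N_{E_x(s)}$ asymptotically attains equality in \eqref{eq:iso}, and the usual concentration argument applies.
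Namely, since $v\mapsto v^{(k-1)/k}$ is strictly concave, $N$ is $L^1$-close to the indicator of $\{N\ge1\}$.
By the relative isoperimetric inequality, some unit ball contains a definite part of this set.
Around that ball the sets subconverge in $L^1_{loc}(\R^k)$.
By strict concavity again, no volume escapes to infinity.
So the limit is isoperimetric, and hence a ball of radius $s$.

Consequently, in normal coordinates at $p_x$ and along a subsequence, $N_{E_x(s)}\to1_{B^s}$ for all $s$, where the $B^s$ are nested balls of radius $s$ and $B^1$ is centered at $0$.
For every $K$, the functions $\bar f_*(K-b)_+$ converge to $\int_0^K1_{B^s}\,ds$.
This limit is $1$-Lipschitz by \eqref{eq:push} and \eqref{eq:euclid}.
It is at least $K-s$ on $B^s$ and vanishes outside $B^K$.
So the balls are concentric, which proves \eqref{eq:ball}.

For \eqref{eq:lens} we may assume that $p_{x'}$ converges in these coordinates, since otherwise both terms are negligible along a subsequence.
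Let $E=E_x(1)$ and $E'=E_{x'}(s)$, with limit balls $B$ and $B'$.
By compactness in $BV$, $N_{E\cap E'}$ subconverges to $1_A$ for some $A\subset B\cap B'$, and then $N_{E\cup E'}\to1_B+1_{B'}-1_A$.
Since $|\partial(E\cap E')|+|\partial(E\cup E')|\le|\partial E|+|\partial E'|$, we get
\[
\int|\nabla1_A|+\int|\nabla(1_B+1_{B'}-1_A)|\le|\partial B|+|\partial B'|=\int|\nabla(1_B+1_{B'})| .
\]
So $\nabla1_A$ is supported on $\partial B\cup\partial B'$, and $A$ is either empty or equal to $B\cap B'$.
The sets $E'$ increase with $s$, and so do the sets $E\cap E'$ and $E'\setminus E$.
Hence the same alternative holds for all $s$ with $B\cap B'\ne\emptyset$.
\end{proof}

For regular points write $x\sim x'$ if $|E_x(r)\cap E_{x'}(r)|\ge\frac12|B_r|$.
Let $\ell=c_kr$, where $c_k<\frac1{100}$ is so small that two Euclidean balls of radius $r$ with centers at distance $20\ell$ share at least $\frac9{10}$ of their volume.

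\begin{lemma}\label{lem:lift}
If $r$ is small enough, then the following holds.
\begin{enumerate}
\item[(a)] On any set of regular points $x$ whose centers $p_x$ are within $20\ell$ of each other, $\sim$ is an equivalence relation.
\item[(b)] Every regular $x$ has a neighborhood in which $x'\sim x$ and $d(p_x,p_{x'})\le\ell$.
\item[(c)] Let $\delta'\le\delta$, let $x$ be $\delta'^4$-regular, and let $d(p_x,q)\le2\ell$. Then there is a $\delta'$-regular $x'\sim x$ with $d(p_{x'},q)\le\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), by \eqref{eq:lens}, each overlap is either at most $0.01|B_r|$ or at least $0.89|B_r|$. This implies transitivity.
For (b), the level sets of $G_x$ are null sets, because $\Delta G_x>0$ away from $x$.
So $|E_x(r)\triangle E_{x'}(r)|\to0$ as $x'\to x$, and \eqref{eq:ball} applies.

Suppose that (c) fails along a sequence with $r\to0$.
Rescale as above, so that $(r^2-\Delta)G=\omega\delta_x$, and assume that $q\to q_\infty\in\R^k$.
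Let $A$ be the set of $\delta'$-regular points of $E_x(1)$. By \eqref{eq:most}, $|E_x(1)\setminus A|\to0$.
Fix a non-zero smooth function $\psi\ge0$ supported in $B(q_\infty,c_k/2)$, and set
\[
h=-1_A\,(\Delta_{\R^k}\psi)\circ\bar f,\qquad P(x')=\int G_{x'}h,\qquad u=(1-b^2)_+ .
\]
By \eqref{eq:ball}, $\int hu\to-\int(1-|z|^2)\Delta\psi\,dz=2k\int\psi>0$.
Since $(r^2-\Delta)P=\omega h$, the Cauchy--Schwarz inequality gives
\[
\omega\Big(\int hu\Big)^2\le\int(|\nabla u|^2+r^2u^2)\int hP\le C\sup_A|P| .
\]
So there are $x'\in A$ with $|P(x')|\ge c$.
We now use $G_{x'}=(k-2)\int_0^\infty s^{1-k}1_{E_{x'}(s)}\,ds$ and \eqref{eq:lens}, and control small $s$ by \eqref{eq:UI}.
It follows that $p_{x'}$ stays bounded and that, along a subsequence with $p_{x'}\to p$,
\[
P(x')\to-\iota\int|z-p|^{2-k}\Delta\psi\,dz=\iota\,\omega\,\psi(p).
\]
Hence $\iota=1$ and $|p-q_\infty|\le c_k/2$. So $x'$ eventually has the required properties, a contradiction.
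\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}(a)]
We imitate the proof that a covering of a simply connected space is trivial.
Triangulate $\bar Y$ by simplices of diameter at most $\ell$.
Let $x_0\in W\times\Sigma$, and let $q_0$ be a vertex within $\ell$ of $p_{x_0}$.
A \emph{lift} of an edge path $q_0,\dots,q_m$ is a chain of regular points $x_0\sim x_1\sim\dots\sim x_m$ with $d(p_{x_i},q_i)\le\ell$.
By Lemma \ref{lem:lift}(a), the end points of two lifts of the same path are equivalent.
The same is true for two paths which differ by an elementary homotopy inside one simplex.

Fix a path from $q_0$ to each vertex, the one to $q_0$ being trivial.
As $\bar Y$ is simply connected, for each edge $qq'$ the path to $q$ followed by this edge can be turned into the path to $q'$ by finitely many elementary homotopies.
Let $L=L(Y,r)$ bound the lengths of all paths which occur, for all choices of $q_0$.
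If $\delta_0\le\delta^{4^{L+1}}$, then by Lemma \ref{lem:lift}(c) all these paths have lifts consisting of $\delta^4$-regular points.
We obtain $\delta^4$-regular points $x_q$ with $d(p_{x_q},q)\le\ell$ and $x_{q_0}=x_0$, such that $x_q\sim x_{q'}$ for every edge $qq'$.

The vertices in a ball $B(p,5\ell)$ can be joined by edge paths in $B(p,6\ell)$, so the corresponding points $x_q$ are all equivalent.
Together with Lemma \ref{lem:lift}(a) and (b), this shows that the condition
\begin{equation}\label{eq:attached}
x\sim x_q\quad\text{for all vertices }q\in B(p_x,4\ell)
\end{equation}
is open and closed in $W\times\Sigma$. It holds at $x_0$, and hence on all of $W\times\Sigma$.

Choose a maximal $\ell$-separated set of vertices $q$, with Voronoi cells $C_q\subset \overline{B(q,2\ell)}$. There are $O(r^{-k})$ of them.
Let $S$ be the set of regular points in $\bigcup_q\big(E_{x_q}(r)\cap\bar f^{-1}(C_q)\big)$.
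By \eqref{eq:ball}, $|S|\le|\bar Y|+o(1)$.
For $x\in W\times\Sigma$, a bounded number of cells $C_q$ meet $B(p_x,\ell)$.
For each of these, \eqref{eq:attached} and \eqref{eq:lens} give $|E_x(\ell)\setminus E_{x_q}(r)|=o(r^k)$.
With \eqref{eq:ball} and \eqref{eq:most} we conclude that $|E_x(\ell)\cap S|\ge(1-o(1))|B_\ell|$.
Since $G_x(z)=G_z(x)$,
\[
(1-o(1))|B_\ell|\,|W\times\Sigma|\le\int_{W\times\Sigma}|E_x(\ell)\cap S|\,dx\le\int_S|E_z(\ell)|\,dz\le(1+o(1))|B_\ell|\,|\bar Y| .
\]
Fixing a small $r$, and then $\delta_0$, completes the proof.
\end{proof}

\subsection{Cutting off a sheet}

\begin{proposition}\label{prop:cut}
Let $W$ be as in Theorem \ref{thm:regular}, and let $\kappa>0$ be small, depending only on $(Y,g_0)$.
Let $u:M\to[0,1]$ be Lipschitz with $\max u\ge0.9$ and $\{u>0\}\subset W$.
Suppose that $u$ is smooth with $\Delta u\ge-\kappa$ on $\{u>0\}$.
Then $|\{u>0.8\}|\ge v_0$.
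If also $\int u^2(1-J)\le\kappa$, then there is a connected smooth domain $\Omega\subset\{u>0.3\}$ with
\begin{equation}\label{eq:cut}
|\partial\Omega|\le C\kappa^{\frac{n-1}{n-2}},\qquad\int_Y|N_\Omega-1|\le C\kappa^{\frac n{n-2}},\qquad\int_\Omega(1-J)\le C\kappa .
\end{equation}
\end{proposition}

\begin{proof}
The first claim is Theorem \ref{thm:regular}(b), applied to $(u-0.8)_+$.
Next, $\int|\nabla u|^2\le\kappa|W|\le C\kappa$.
So there are $t_1\in(0.1,0.2)$ and $t_2\in(0.7,0.8)$ for which $\{u>t_i\}$ has perimeter at most $C\sqrt\kappa$.
The volumes of these two sets lie between $v_0$ and $\frac54|Y|$, so $m=1$ in \eqref{eq:median} for both.
Hence both volumes are close to $|Y|$, and $|\{0.2<u<0.7\}|\le v_0$.

We now use a standard truncation argument, cf.\ \cite{BCLS}.
Let $\varphi=\min\{u-0.2,\,0.7-u\}_+$.
Theorem \ref{thm:regular}(b) bounds the first Dirichlet eigenvalue of $\{\varphi>t\}$ from below for almost every $t>0$. Thus
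\[
t^2|\{\varphi>2t\}|\le\int(\varphi-t)_+^2\le C\kappa\,|\{\varphi>t\}|^{2/n}.
\]
Therefore $\Lambda=\sup_tt^{2n/(n-2)}|\{\varphi>t\}|$ satisfies $\Lambda\le C\kappa\Lambda^{2/n}$, and so $|\{0.3<u<0.6\}|\le C\kappa^{n/(n-2)}$.
By the coarea formula, there is a regular value $t\in(0.3,0.6)$ with
\[
|\partial\{u>t\}|\le C\kappa^{\frac12}\kappa^{\frac n{2(n-2)}}=C\kappa^{\frac{n-1}{n-2}}.
\]
Apply \eqref{eq:median} to each component of $\{u>t\}$.
The medians are non-negative and add up to $1$.
The component with median $1$ satisfies \eqref{eq:cut}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:targets} in even dimensions}\label{S:even}

We may orient $M$ so that $d>0$.
In any dimension it suffices to find $d$ disjoint connected smooth domains $\Omega_j$ which satisfy \eqref{eq:cut} with $\kappa=C\varepsilon$, and $\int_{\Omega_j}\dd\le C\varepsilon$.
Indeed, such domains are $C\varepsilon$-sheets, and \eqref{eq:main1} and \eqref{eq:main2} follow.
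For \eqref{eq:main3}, intersect the open set from Lemma \ref{lem:sheet}(a) with $\{|g-f^*g_0|_g<\tau\}$, use Markov's inequality, and pass to a smooth subset at a cost of at most $\varepsilon$ in volume.

\begin{proof}[Proof of Theorem \ref{thm:targets}, and hence of Theorem \ref{thm:main} for even $n$]
We use the Dirac bundle $\mathcal S=\mathcal S^+\oplus\mathcal S^-$ and the endomorphism $\V$ of Appendix \ref{app}. They satisfy $\mathcal R\ge\V-\frac\varepsilon4$.
The space $\mathcal H$ of harmonic sections of $\mathcal S^+$ has dimension at least $\chi d$, where $\chi=\chi(Y)>0$.

Let $\phi\in\mathcal H$ with $\max|\phi|=1$.
If $|\phi(y)|^2\ge1-\delta$, then \eqref{eq:bochner}, \eqref{eq:nu} and Lemma \ref{lem:even} give
\[
\nu_y^1(1-J)\le C\nu_y^1\big(\langle\V\phi,\phi\rangle+1-|\phi|^2\big)\le C(\delta+\varepsilon).
\]
So we can fix $\delta\in(0,\frac12)$, depending only on $Y$, such that $\{|\phi|^2\ge1-\delta\}$ consists of $\delta_0$-regular points whenever $\varepsilon\le\delta$.
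Let $W(\phi)$ be a component of the set of $\delta_0$-regular points in which $|\phi|$ attains its maximum, and set
\begin{equation}\label{eq:u}
u=\delta^{-1}(|\phi|^2-1+\delta)_+\,1_{W},\qquad W=W(\phi).
\end{equation}
On $\{u>0\}$ we have $\Delta u\ge|\nabla\phi|^2+\langle\V\phi,\phi\rangle-C\varepsilon$.
Multiply by $u$, integrate, and use $|W|\le\frac54|Y|$ and Lemma \ref{lem:even}. This gives
\[
\int u\big(|\nabla\phi|^2+\langle\V\phi,\phi\rangle+\dd+1-J\big)\le C\varepsilon .
\]
Proposition \ref{prop:cut} now provides a domain $\Omega(\phi)\subset W(\phi)$ with the required estimates.

It remains to find $d$ different components.
Choose inductively $\phi_1,\dots,\phi_{\chi d}\in\mathcal H$ with $\max|\phi_l|=1$ and
\[
\int_{\Omega(\phi_i)}\langle\phi_l,\phi_i\rangle=0\qquad\text{for }i<l.
\]
Suppose that $\chi+1$ of these sections have the same component $W$.
By Lemma \ref{lem:sheet}(c), the intersection $U$ of their domains is a $C\varepsilon$-sheet.
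In particular, it differs from each of these domains by a set of volume at most $C\varepsilon$.
Lemma \ref{lem:sheet}(b) gives $\int_U|\langle\phi_l,\phi_i\rangle|\le C\sqrt\varepsilon$ for any two of the sections.
So at some point of $U$ they all satisfy
\[
|\phi_i|^2\ge\tfrac12,\qquad|\langle\phi_l,\phi_i\rangle|\le C\sqrt\varepsilon\quad(i\ne l),\qquad\langle\V\phi_i,\phi_i\rangle\le C\varepsilon .
\]
Then $\V$ has $\chi+1$ eigenvalues of size at most $C\varepsilon$ at this point, which contradicts Lemma \ref{lem:even} for small $\varepsilon$.
Hence at least $d$ different components occur.
\end{proof}

\section{Proof of Theorem \ref{thm:main} in odd dimensions}

Let $n$ be odd, $Y=S^n$ and $d>0$.
We use the operators $D_s$, the endomorphism $\V$ and the rank one projection $\Pi$ of Appendix \ref{app:odd}.
There are two new difficulties.
The harmonic sections belong to different values of $s$, and $\partial_sD_s$ involves $df$, for which we have no bound.
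Moreover, $\V$ does not see the sign of $J$.

We use parameters $\delta$ and $s_0$, to be fixed in this order, with
\[
\eta:=4ns_0\le\delta,\qquad\varepsilon\le s_0^3,\qquad a_0:=|\log\delta|^{-1}.
\]
In this section $o(1)$ refers to $\delta\to0$, uniformly in all other data.
Let $\mathcal K$ be the set of continuous $W^{1,2}$ sections $\phi$ with $\max|\phi|=1$ and $|D_s\phi|\le\eta$ for some $|s|\le s_0$. Set
\[
\mathcal O=\bigcup_{\phi\in\mathcal K}\{|\phi|^2>1-2\delta\}.
\]

For $|s|\le s_0$ and $D=D_s$ we have $\mathcal R\ge\frac12\V-\varepsilon\ge\frac12\Pi^\perp-\varepsilon$.
If $\psi_t=e^{-tD^2}\psi_0$, then $F=|\psi_t|^2+\frac{2t}n|D\psi_t|^2$ satisfies $(\partial_t-\Delta)F\le2\varepsilon F$.
So for $t\le1$ the operators $e^{-tD^2}$ and $De^{-tD^2}$ have norms at most $e^{\varepsilon t}$ and $Ct^{-1/2}$ on $L^\infty$.
Replacing $\phi\in\mathcal K$ by $e^{-\varepsilon}e^{-D^2}\phi$, we find for each $y\in\mathcal O$ a parameter $s$ and a smooth section with
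\begin{equation}\label{eq:smooth}
|\phi|\le1,\qquad|D\phi|+|D^2\phi|\le C\delta,\qquad|\phi(y)|^2\ge1-C\delta .
\end{equation}

\subsection{A Poincar\'e inequality}

The next lemma is a Bochner argument in the style of Bakry and \'Emery, with $\Pi^\perp$ in the role of a positive Ricci tensor.

\begin{lemma}\label{lem:poincare}
Let $y\in\mathcal O$, $a\in[a_0,1]$ and $\nu=\nu_y^a$. Every Lipschitz function with $|u|\le1$ satisfies
\[
\nu(u^2)-\nu(u)^2\le C\nu(|\nabla u|^2)+o(1).
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is smooth.
Call a quantity \emph{negligible} if it is at most $C\sqrt\delta\,a^{-C}$. Such quantities are $o(1)$.
Let $v=a(a-\Delta)^{-1}u$, so that $|v|\le1$ and $v(y)=\nu(u)$.
Applying \eqref{eq:nu} to $v^2$ gives
\begin{equation}\label{eq:var}
\nu(u^2)-\nu(u)^2=\nu((u-v)^2)+2a^{-1}\nu(|\nabla v|^2).
\end{equation}
In particular, $\nu(|\nabla v|^2)\le1$.
Take $\phi$ as in \eqref{eq:smooth} and $q=1-|\phi|^2$.
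Then $-\Delta q\ge2|\nabla\phi|^2+|\Pi^\perp\phi|^2-C\delta$, and \eqref{eq:nu} gives $\nu(aq+|\nabla\phi|^2+|\Delta q|)\le C\delta$.
Applying \eqref{eq:nu} to $qv^2$ then shows that $\nu(q|\nabla v|^2)$ is negligible.

Let $\psi=a(a+D^2)^{-1}(u\phi)$ and $\varrho=\psi-v\phi$.
We have $|\psi|\le2$ by the maximum principle, and $(a+D^2)\varrho=2\nabla_{\nabla v}\phi-vD^2\phi$.
So by \eqref{eq:bochner} and \eqref{eq:nu},
\[
\nu\big(|\nabla\varrho|^2+(\tfrac a2-\varepsilon)|\varrho|^2\big)\le C\nu(|\nabla v||\nabla\phi|+\delta)\le C\sqrt\delta .
\]
Thus $\beta=D\psi$ has the form $\beta=\nabla v\cdot\phi+\xi$, with $\nu(|\xi|^2)$ negligible.
Since $\Pi\,c(X)\,\Pi=0$ for all tangent vectors $X$, we have pointwise
\begin{equation}\label{eq:pointwise}
|\nabla v|\le|\beta|+|\xi|+\sqrt q\,|\nabla v|,\qquad|\beta|\le|\Pi^\perp\beta|+|\beta||\Pi^\perp\phi|+2|\xi|+\sqrt q\,|\nabla v| .
\end{equation}

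Next, $(a+D^2)\beta=a\beta_0$, where $\beta_0=D(u\phi)$ satisfies $|\beta_0|\le|\nabla u|+C\delta$.
For any positive function $Q$,
\[
\Delta\frac{|\beta|^2}Q=2Q\Big|\nabla\frac\beta Q\Big|^2+\frac2Q\operatorname{Re}\langle\mathcal R\beta+a\beta-a\beta_0,\beta\rangle-\frac{|\beta|^2}{Q^2}\Delta Q .
\]
Take $Q=1$ and $Q=1+q$, and apply \eqref{eq:nu}. As $\delta/a=o(1)$, we obtain
\[
\nu\big(|\nabla\beta|^2+|\Pi^\perp\beta|^2+|\beta|^2|\Pi^\perp\phi|^2\big)\le Ca\,\nu(|\beta||\beta_0|).
\]
By \eqref{eq:pointwise} and Young's inequality, $\nu(|\nabla\beta|^2+|\beta|^2+|\nabla v|^2)\le Ca^2\nu(|\nabla u|^2)$ up to a negligible error.
Finally, $(u-v)\phi=a^{-1}D\beta+\varrho$, and $\nu(q)$ is negligible.
So both terms on the right of \eqref{eq:var} are bounded as claimed.
\end{proof}

\begin{lemma}\label{lem:mixing}
Let $y$ and $y'$ lie in the same component $W$ of $\mathcal O$, and write $\nu_y=\nu_y^{a_0}$.
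\begin{enumerate}
\item[(a)] $\|\nu_y^a-\nu_{y'}\|_1\le C\sqrt a+o(1)$ for all $a\in[a_0,1]$.
\item[(b)] There is a Lipschitz function $\zeta_y\ge0$ with $\zeta_y^2\le\nu_y$, $\int\zeta_y^2=1-o(1)$ and $\int|\nabla\zeta_y|^2=o(1)$.
\item[(c)] If $\nu_y(1-J)=o(1)$, then $\nu_y^1(1-J)=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y\ne y'$, $\nu=\nu_y^a$, $\nu'=\nu_{y'}$ and $u=\nu/(\nu+\nu')$. This is a Lipschitz function. Away from the poles,
\[
-\Delta\frac{\nu\nu'}{\nu+\nu'}=2(\nu+\nu')|\nabla u|^2-a(1-u)^2\nu-a_0u^2\nu' .
\]
As $\nu\nu'/(\nu+\nu')$ is bounded, integration gives $\int(\nu+\nu')|\nabla u|^2\le a$.
By Lemma \ref{lem:poincare}, $u$ is within $\tau=C\sqrt a+o(1)$ of its mean, both in $L^2(\nu)$ and in $L^2(\nu')$.
The two means add up to $1$.
If $\|\nu-\nu'\|_1\le1$, then $\int\min\{\nu,\nu'\}\ge\frac12$, so both means are $\frac12+O(\tau)$. In that case
\[
\|\nu-\nu'\|_1=\int|2u-1|(\nu+\nu')\le C\tau .
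\]
Thus the continuous function $(z,a')\mapsto\|\nu_z^{a'}-\nu_{y'}\|_1$ on the connected set $W\times[a_0,a]$ omits the interval $(C\tau,1)$.
It vanishes at $(y',a_0)$, and (a) follows.

(b) Let $\nu=\nu_y$, and let $t$ be a median of the function $\nu$ with respect to the measure $\nu$.
As in \eqref{eq:Gflux}, the flux of $\nu$ through a level set is at most $a_0$. Hence $\int_{\{t/4<\nu<4t\}}|\nabla\nu|^2/\nu\le Ca_0$.
Apply Lemma \ref{lem:poincare} to $\min\{1,(\nu/t-1)_+\}$ and $\min\{1,(2-2\nu/t)_+\}$, each of which vanishes on at least half of the measure.
This gives $\nu(\{t/2<\nu<2t\})=1-o(1)$.
Take $\zeta_y=\sqrt\nu\,\varphi(\nu/t)$, where $\varphi$ is a fixed cutoff which equals $1$ on $[\frac12,2]$ and is supported in $[\frac14,4]$.

(c) Let $h=\mathsf R(1-J)\in[0,2]$ and $\tau=\nu_y(1-J)+2a_0=o(1)$. By \eqref{eq:nu}, $\nu_y(h)\le\tau$.
Set $u=\log(1+h/\tau)/\log(1+2/\tau)$, so that $h/2\le u\le1$ and $\nu_y(u)=o(1)$.
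Since $\Delta\log(h+\tau)\le1-|\nabla\log(h+\tau)|^2$, \eqref{eq:nu} gives $\nu_y^a(|\nabla u|^2)\le C/|\log\tau|=o(1)$ for all $a\le1$.
For fixed $a$, we combine $\nu_y^1\le a^{-1}\nu_y^a$ with Lemma \ref{lem:poincare} and (a) to obtain
\[
\nu_y^1(u)\le\nu_y^a(u)+a^{-1}\nu_y^a\big(|u-\nu_y^a(u)|\big)\le C\sqrt a+o(1).
\]
As $a$ is arbitrary, $\mathsf R^2(1-J)(y)=\nu_y^1(h)=o(1)$. Now use \eqref{eq:R}.
\end{proof}

\subsection{Recovering the orientation}

Let $W$ be a component of $\mathcal O$.
We call $(s,\lambda)\in[-s_0,s_0]\times[-\eta,\eta]$ a \emph{resonance} of $W$ if there are a measurable function $h:M\to[-\eta,\eta]$ with $h=\lambda$ on $W$, and a solution of $D_s\phi=h\phi$ for which $\max|\phi|=1$ is attained in $W$.
Such a section belongs to $\mathcal K$ and is smooth in $W$.
Following T.~Friedrich \cite{Friedrich}, we set
\[
T_i=\nabla_i^s\phi+\tfrac\lambda nc_i\phi,\qquad e=|T|^2+\langle\V\phi,\phi\rangle\qquad\text{on }W.
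\]
Then $\sum c_iT_i=0$, and \eqref{eq:bochner} and \eqref{eq:Rs} give
\begin{equation}\label{eq:friedrich}
\Delta|\phi|^2\ge e-\Big(\tfrac{2(n-1)}n(\lambda^2-n^2s^2)+\tfrac\varepsilon2\Big)|\phi|^2\qquad\text{on }W.
\end{equation}
At the maximum point this implies
\begin{equation}\label{eq:cone}
\lambda^2\ge n^2s^2-\varepsilon .
\end{equation}
The next identity compares two resonances without any bound on $df$.

\begin{lemma}\label{lem:identity}
Let $(s,\lambda)$ and $(s',\lambda')$ be resonances of $W$ with sections $\phi$ and $\phi'$. Set $\rho=\langle\phi,\phi'\rangle$ and $\mathbf e=e+e'$.
There is a smooth complex vector field $X$ on $W$ with $|X|\le C\sqrt{\mathbf e}$ and
\begin{equation}\label{eq:identity}
\operatorname{div}X=\big(\lambda-\lambda'-n(s-s')J\big)|\rho|^2+O(\mathbf e).
\end{equation}
Wherever $|\phi|^2,|\phi'|^2\ge1-\delta$, we have $1-|\rho|^2\le C(\delta+\mathbf e)$.
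If $s=s'$, then $|\nabla\rho|\le C\sqrt{\mathbf e}$.
\end{lemma}

\begin{proof}
The bound on $1-|\rho|^2$ holds because $\Pi$ has rank one and $\V\ge\Pi^\perp$.
We use the frames and the sign $\sigma$ of Appendix \ref{app:odd}, and put $m_i=\prod_{j\ne i}\mu_j\le1$.
Let $\tilde c_i=\hat c(\operatorname{cof}(df)e_i)=\sigma m_i\hat c_i$, where $\operatorname{cof}$ is the cofactor map, and let
\[
\tilde D_s=\sum_i\tilde c_i\nabla_i^s=\tilde D_0+nsJ,\qquad Z=\sum_i\langle\tilde c_i\phi,\phi'\rangle e_i .
\]
Both are independent of the frames.
The tensor $\operatorname{cof}(df)$ is divergence free by the Piola identity. Hence
\[
\operatorname{div}Z=\langle\tilde D_s\phi,\phi'\rangle-\langle\phi,\tilde D_{s'}\phi'\rangle-n(s-s')J\rho .
\]
Since $\sum c_iT_i=0$,
\[
\tilde D_s\phi=\sum_i(\tilde c_i-c_i)T_i-\frac{\lambda\sigma}n\sum_im_iA_i\phi .
\]
By \eqref{eq:Pi}, we have $|(\tilde c_i-c_i)\phi'|\le C\sqrt{e'}$.
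Also, the bounded endomorphism $-\frac\sigma n\sum m_iA_i$ commutes with $\Pi$ and equals $1+O(\dd)$ on its range.
Hence $\langle\tilde D_s\phi,\phi'\rangle=\lambda\rho+O(\mathbf e)$, and likewise $\langle\phi,\tilde D_{s'}\phi'\rangle=\lambda'\rho+O(\mathbf e)$.

Again by \eqref{eq:Pi}, both $\langle c_i\phi,\phi'\rangle$ and $\langle\hat c_i\phi,\phi'\rangle$ are $O(\sqrt{\mathbf e})$.
Therefore $|Z_i|\le Cm_i\sqrt{\mathbf e}$, and
\[
|\partial_i\rho|=\big|\langle\nabla_i^s\phi,\phi'\rangle+\langle\phi,\nabla_i^{s'}\phi'\rangle+(s-s')\mu_i\langle\hat c_i\phi,\phi'\rangle\big|\le C(1+|s-s'|\mu_i)\sqrt{\mathbf e}.
\]
As $m_i\mu_i=|J|\le1$, we get $Z(\bar\rho)=O(\mathbf e)$. So $X=\bar\rho Z$ satisfies \eqref{eq:identity}.
\end{proof}

The points $(\pm s_0,0)$ divide the boundary of $[-s_0,s_0]\times[-\eta,\eta]$ into a closed upper arc and a closed lower arc.
We call $W$ \emph{active} if it has resonances on both arcs.

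\begin{lemma}\label{lem:active}
If $\delta$ is small enough, then each active component $W$ has a sign $\sigma_W$ with the following properties.
Its resonances on the upper arc have $s=\sigma_Ws_0$ and $0<\lambda<\eta$, and those on the lower arc have $s=-\sigma_Ws_0$.
If $u$ and $u'$ are defined by \eqref{eq:u} from two resonances, then $\max(u+u')\ge1.9$.
If $\sigma_W=1$, then all points of $W$ are $\delta_0$-regular.
\end{lemma}

\begin{proof}
Consider two resonances with maximum points $y,y'\in W$.
Applying \eqref{eq:nu} to $u^2$ and using \eqref{eq:friedrich} gives
\[
\nu_y\big(a_0(1-u^2)+|\nabla u|^2+\delta^{-1}ue\big)\le C\eta^2/\delta\le C\delta ,
\]
and the same holds for $u'$.
By Lemma \ref{lem:mixing}(a), $\nu_y(u+u')=2-o(1)$, which proves the claim on $u+u'$.
By Lemma \ref{lem:mixing}(a) and (b), the function $\zeta=\min\{u\zeta_y,u'\zeta_{y'}\}$ satisfies
\[
\|\zeta^2-\nu_y\|_1=o(1),\qquad\int|\nabla\zeta|^2=o(1),\qquad\int\zeta^2\mathbf e\le C\eta^2 .
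\]
It has compact support in $W$. Testing \eqref{eq:identity} with $\zeta^2$ yields
\begin{equation}\label{eq:slope}
\lambda-\lambda'=n(s-s')\,\nu_y(J)+o(1)\,s_0 .
\end{equation}

Now let $(s,\lambda)$ lie on the upper arc and $(s',\lambda')$ on the lower arc.
By \eqref{eq:slope}, $\lambda-\lambda'\le(2n+o(1))s_0<\eta$, so both points lie on the vertical sides and $\lambda<\eta$.
Then \eqref{eq:cone} gives $\lambda\ge(n-o(1))s_0$ and $-\lambda'\ge(n-o(1))s_0$.
So \eqref{eq:slope} forces $s=-s'=\sigma_Ws_0$ and $\nu_y(1-\sigma_WJ)=o(1)$ for a sign $\sigma_W$.
By Lemma \ref{lem:mixing}(a), the last estimate holds for all $y\in W$. In particular, the sign depends only on $W$.
The final claim follows from Lemma \ref{lem:mixing}(c) and \eqref{eq:smooth}.
\end{proof}

We now fix $\delta=\delta(n)$ so small that Lemma \ref{lem:active} holds and $C\delta\le\frac1{10}$ in Lemma \ref{lem:identity}.

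\begin{proposition}\label{prop:odd}
There is a choice of $s_0=s_0(n)$ such that the following holds for small $\varepsilon$.
Let $W$ be active with $\sigma_W=1$, and let $\phi$ belong to a resonance on the upper arc.
Then $W\cap\{|\phi|^2>1-\delta\}$ contains a connected smooth domain $\Omega$ which satisfies \eqref{eq:cut} with $\kappa=C\varepsilon$, and $\int_\Omega(e+\dd)\le C\varepsilon$.
\end{proposition}

\begin{proof}
Until $s_0$ is fixed, constants are independent of it.
Let $\phi'$ belong to a resonance on the lower arc.
Write the two resonances as $(s_0,ns_0+p)$ and $(-s_0,-ns_0-p')$.
By \eqref{eq:cone}, $p,p'\ge-\varepsilon/s_0$. Set
\[
\kappa=\varepsilon+s_0(p_++p'_+)\le Cs_0^2,\qquad v=(u+u'-1)_+ .
\]
Then $\max v\ge0.9$, and by \eqref{eq:friedrich} we have $\Delta v\ge\mathbf e-C\kappa$ on $\{v>0\}$.
Since $|W|\le\frac54|S^n|$, multiplying by $v$ and integrating gives
\begin{equation}\label{eq:energy}
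\int\big(|\nabla v|^2+v\,\mathbf e\big)\le C\kappa .
\end{equation}
For small $s_0$, the first part of Proposition \ref{prop:cut} and Lemma \ref{lem:identity} show that $I=\int v^2|\rho|^2$ lies between $c$ and $C$.
Testing \eqref{eq:identity} with $v^2$ gives
\[
(p+p')I+2ns_0\int v^2|\rho|^2(1-J)\le C\kappa=C\varepsilon+Cs_0(p_++p_+').
\]
Fix $s_0$ so small that the last term can be absorbed on the left.
Then $p_++p'_+\le C\varepsilon$, so $\kappa\le C\varepsilon$, and $\int v^2|\rho|^2(1-J)\le C\varepsilon$.
As $1\le2|\rho|^2+C\mathbf e$ on $\{v>0\}$, \eqref{eq:energy} gives $\int v^2(1-J)\le C\varepsilon$.
Proposition \ref{prop:cut} provides $\Omega$, and the last estimate follows from \eqref{eq:energy} and $\V\ge c\dd$.
\end{proof}

\subsection{Counting the spheres}

\begin{proof}[Proof of Theorem \ref{thm:main} for odd $n$]
By Proposition \ref{prop:odd} and the reduction at the start of Section \ref{S:even}, it suffices to show that at least $d$ components are active with $\sigma_W=1$.

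Elliptic estimates on the fixed manifold $M$ show that $\mathcal K$ is equicontinuous.
So only finitely many components $W_1,\dots,W_L$ of $\mathcal O$ contain a maximum point of the length of a section in $\mathcal K$.
If $W_l$ is not active, choose for it an arc without resonances. If it is active, choose the upper arc.

Consider the self-adjoint operators $D_s-\sum_lh_l1_{W_l}$, where $|s|\le s_0$ and $|h_l|\le\eta$.
We join $D_{-s_0}$ to $D_{s_0}$ by a path on which each $(s,h_l)$ stays on the arc chosen for $W_l$.
First, at $s=-s_0$, move the $h_l$ one at a time from $0$ to $\pm\eta$.
Then increase $s$ to $s_0$.
Finally, move the $h_l$ back to $0$, again one at a time.
By \eqref{eq:Rs}, $D_s$ is invertible for $s_0\le|s|\le\frac12$.
Since the parameter space is convex, our path has spectral flow $d$.

A non-zero element of a kernel along this path attains its maximal length in some $W_l$, and then $(s,h_l)$ is a resonance of $W_l$.
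By Lemma \ref{lem:active}, $W_l$ is active, $s=\sigma_{W_l}s_0$, and $h_l$ is the parameter being moved.
If $\sigma_{W_l}=-1$, the operators decrease along this segment, so its spectral flow is at most $0$.

It remains to show that the segment contributes at most $1$ when $W=W_l$ has $\sigma_W=1$.
Otherwise the dimensions of the kernels along it add up to at least $2$.
Then there are two kernel elements $\phi_1,\phi_2$, with maximal length $1$, such that $\rho=\langle\phi_1,\phi_2\rangle$ satisfies $\int_W\rho=0$.
Indeed, this follows from self-adjointness if they belong to different values of $h_l$, and it can be arranged if they belong to the same value.
Let $U$ be the intersection of their domains from Proposition \ref{prop:odd}.
By Lemma \ref{lem:sheet}(c), it is a $C\varepsilon$-sheet.
By Lemma \ref{lem:identity}, $\int_U|\nabla\rho|\le C\sqrt\varepsilon$ and $\int_U|\rho|\ge\frac9{10}|U|-C\varepsilon$.
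So Lemma \ref{lem:sheet}(b) gives $|\int_U\rho|\ge\frac12|S^n|$ for small $\varepsilon$.
On the other hand, $|W\setminus U|\le\frac14|S^n|+C\varepsilon$. This contradicts $\int_W\rho=0$.
\end{proof}

\appendix

\section{The twisted Dirac operator}\label{app}

Let $Y$ be $S^n$ or as in Theorem \ref{thm:targets}. In both cases the curvature operator is non-negative and $0<\Ric_{g_0}<\frac12R_{g_0}$, see \cite[Section 1]{GS}.
The Dirac bundle $\mathcal S=\mathcal S(M)\otimes f^*\mathcal S(Y)$ is globally defined because $w_2(M)=f^*w_2(Y)$.
Write its curvature term as
\[
\mathcal R=\tfrac14(R_g-R_{g_0}\circ f)+\V .
\]
Then $\V$ depends continuously on $df$ and the curvature of $Y$, and on nothing else.
At a given point, choose orthonormal frames with $df(e_i)=\mu_i\hat e_i$, and let $K_{ij}$ be the sectional curvature of $\hat e_i\wedge\hat e_j$.
The estimate of \cite[Section 1.2]{GS} states that
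\[
\V\ge\tfrac18\sum_{i\ne j}K_{ij}(1-\mu_i^2\mu_j^2).
\]
For even $n$, the product of the two chiralities splits $\mathcal S$ into $\mathcal S^+\oplus\mathcal S^-$, and the index of $D$ on $\mathcal S^+$ is $\chi(Y)\deg f$, see \cite[Section 2.2]{GS}.
Here $\mathcal S^+$ is the summand which consists of the even forms when $f$ is the identity.

\begin{lemma}\label{lem:even}
We have $\V\ge c\dd$.
If $n$ is even, then $\V\ge c(\dd+1-J)$ on $\mathcal S^+$, and at each point at most $\chi(Y)$ eigenvalues of $\V$ are smaller than $c$.
\end{lemma}

\begin{proof}
For the first claim we may assume by continuity that $\mu_n>0$.
Let $x_i=-\log\mu_i$. Then $x_i+x_j\ge0$ for $i\ne j$, and $x_n=\max|x_i|$. We have
\[
\sum_{i<j}K_{ij}(x_i+x_j)=\sum_i\Ric_{ii}x_i=\sum_{i\ge2}\Ric_{ii}(x_i+x_1)-(R_{g_0}-2\Ric_{11})x_1 .
\]
This is at least $cx_n$, by the second expression if $x_1\ge0$ and by the third if $x_1<0$.
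By concavity, $x_n(1-\mu_i^2\mu_j^2)\ge c\,\dd\,(x_i+x_j)$. Hence $\V\ge c\dd$.

By this bound and continuity, it suffices to check the other claims where $df$ is an isometry.
There $\V$ is the Weitzenb\"ock operator of $Y$ on forms, and $\mathcal S^+$ consists of the odd forms if $J=-1$.
For positive curvature operator, the kernel of this operator is $\Lambda^0\oplus\Lambda^n$, and $\chi(Y)=2$, see \cite{GM}.
For a symmetric space, the kernel consists of the holonomy invariant forms.
These represent $H^*(Y;\mathbb C)$, which vanishes in odd degrees when $\chi(Y)\ne0$.
In both cases the kernel has dimension $\chi(Y)$ and contains only even forms.
\end{proof}

\subsection{Odd dimensional case}\label{app:odd}

Let $n$ be odd and $Y=S^n$.
Denote by $c(\cdot)$ and $\hat c(\cdot)$ the commuting Clifford multiplications on the two factors of $\mathcal S$.
We choose the spinor modules so that the product of the two Clifford volume elements, for positively oriented frames, is $-1$.
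In the frames above, take $(e_i)$ positively oriented and let $\sigma=\pm1$ be the orientation of $(\hat e_i)$, so that $J=\sigma\prod\mu_i$.
Put $c_i=c(e_i)$, $\hat c_i=\hat c(\hat e_i)$ and $A_i=c_i\hat c_i$.
The $A_i$ are commuting self-adjoint involutions with $\prod A_i=-\sigma$, and Llarull's computation \cite{Llarull} gives
\[
\V=\tfrac14\sum_{i\ne j}(1-\mu_i\mu_jA_iA_j).
\]
Both $c_i$ and $\hat c_i$ commute with $A_i$ and anticommute with $A_j$ for $j\ne i$.
So all $2^{n-1}$ sign patterns with product $-\sigma$ occur with the same multiplicity.
As $\mathcal S$ has rank $2^{n-1}$, the joint eigenspaces are lines.
Let $\Pi$ be the projection onto the line on which all $A_i$ equal $-\sigma$, and let $\Pi^\perp=1-\Pi$. Then
\begin{equation}\label{eq:Pi}
\V\ge\Pi^\perp,\qquad\V\ge c\dd,\qquad\Pi c_i\Pi=\Pi\hat c_i\Pi=0,\qquad c_i\Pi=\sigma\hat c_i\Pi .
\end{equation}
The projection $\Pi$ is only used pointwise and is never differentiated.

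For $|s|\le\frac12$, let $D_s$ be the Dirac operator of the metric connection $\nabla_X^s=\nabla_X-s\,\hat c(df(X))$.
By \cite[Example 2]{BZ}, see also \cite{LSW}, its twisting curvature is $1-4s^2$ times that of $\nabla$, and the spectral flow of $(D_s)_{|s|\le1/2}$ is $\deg f$ up to a sign which depends only on conventions.
Thus the curvature term of $D_s$ is
\begin{equation}\label{eq:Rs}
\mathcal R_s=\tfrac14\big(R_g-n(n-1)\big)+n(n-1)s^2+(1-4s^2)\V .
\end{equation}
For $f=\operatorname{Id}_{S^n}$, this shows that a kernel occurs only at $s=0$ and lies in the range of $\Pi$, where $\partial_sD_s=-\sum A_i=n>0$.
So with our conventions the spectral flow is $+\deg f$.

\end{document}
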